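\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\sm{\setminus}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Growth of periodic quotients]{Sharp growth asymptotics for periodic quotients of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
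We study the exponential growth of the periodic quotient $G/G^n$ of a non-elementary torsion-free hyperbolic group $G$ as the odd exponent $n$ tends to infinity. We prove that the loss in the growth exponent has exact order $e^{-\omega\tau n/2}$, where $\omega$ is the growth exponent of $G$ and $\tau$ is its shortest translation length. The previous general bound, due to Coulon, was $O(1/n)$. We also find the leading constant for closed hyperbolic manifolds, and the first two correction terms for free Burnside groups.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

Let $G$ be a non-elementary torsion-free hyperbolic group and let $G^n$ be the subgroup generated by all $n$th powers. For large odd $n$ the periodic quotient $G/G^n$ is infinite. This is due to Novikov and Adian \cite{NA} for free groups and to Ol'shanskii \cite{O} in general; see also \cite{DG}. To measure how much of $G$ survives, one compares the exponential growth exponent $\omega$ of $G$ with the exponent $\omega_n$ of $G/G^n$. Hyperbolic groups are growth tight \cite{AL, S}, so $\omega_n<\omega$. Coulon \cite{C1} raised the question of what $\omega_n$ can be, and proved for word metrics that
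\[
\omega-\omega_n=O(1/n) \qquad \text{as } n\to\infty, \ n \text{ odd}.
\]
For a free group of rank $m$ with a free basis, he refined a counting argument of Adian \cite{A} to obtain
\[
\omega-\omega_n=O\big((2m-1)^{-n/2}\big).
\]
As far as we know these remain the best bounds. They leave open the true order of $\omega-\omega_n$ for a general hyperbolic group, and the leading constant even for free groups.

In this paper we determine the order of $\omega-\omega_n$ for every $G$ and every geometric action. We also compute the leading constant for closed hyperbolic manifolds and for free Burnside groups.

Our setting throughout is the following.
\begin{itemize}
\item $X$ is a proper geodesic Gromov hyperbolic space with a base point $o$;
\item $G$ is a torsion-free, non-cyclic group acting properly and cocompactly by isometries on $X$.
\end{itemize}
Such an action is free. Examples are the action of $G$ on any of its Cayley graphs, and the action of the fundamental group of a closed negatively curved manifold on the universal cover. Write $|g|=d(o,go)$ and $\B(r)=\{g\in G:|g|\le r\}$, and let $\pi_n:G\to G/G^n$ be the quotient map. The \emph{growth exponents} are
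\[
\omega=\lim_{r\to\infty}\frac1r\log\#\B(r), \qquad \omega_n=\lim_{r\to\infty}\frac1r\log\#\pi_n(\B(r)),
\]
where the limits exist by submultiplicativity. The \emph{translation length} of $g$ is $\ell(g)=\lim_{k}|g^k|/k$, and the \emph{systole} is $\tau=\min_{g\ne1}\ell(g)>0$.

\begin{theorem}
\label{thm:main}
Let $G$ and $X$ be as above. There is $C\ge1$ such that for all sufficiently large odd $n$,
\[
C^{-1}e^{-\omega\tau n/2}\le \omega-\omega_n\le Ce^{-\omega\tau n/2}.
\]
\end{theorem}

In particular $\omega$ and the sequence $(\omega_n)_n$ determine the systole. The exponent has a simple source: a path which winds more than $n/2$ times around a closed geodesic can be shortened in the quotient by going round the other way. We regard the rays which do this as falling into a hole, and show that $\omega-\omega_n$ is governed by the resulting escape rate.

\subsection{Exact constants}

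When $X=\HH^d$ we have $\omega=d-1$, and $\omega_n$ is the volume entropy of the cover $\HH^d/G^n$. Let $\Omega_j$ denote the volume of the unit $j$-sphere, so $\Omega_0=2$.

\begin{theorem}
\label{thm:manifold}
Let $M=\HH^d/G$ be a closed hyperbolic manifold of dimension $d\ge2$, with systole $\tau$ and with $N$ oriented closed geodesics of length $\tau$. Then
\[
\lim_{n\to\infty,\ n \text{ \rm odd}} e^{(d-1)\tau n/2}\,(d-1-\omega_n)=\kappa:=\frac{2^{d-1}\,\Omega_{d-2}^2}{(d-1)\,\Omega_{d-1}}\cdot\frac{N\tau}{\vol(M)}.
\]
\end{theorem}

For example, $\kappa=N\tau/(\pi^2(g-1))$ for an orientable surface of genus $g$, and $\kappa=2\pi N\tau/\vol(M)$ in dimension three.

\begin{theorem}
\label{thm:free}
Fix $m\ge2$ and put $q=2m-1$. Let $\lambda_n=e^{\omega_n}$ be the growth rate of the free Burnside group $B(m,n)$ with respect to its standard generators. Then as $n\to\infty$ through odd integers,
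\[
\lambda_n=q-(q-1)\,q^{-(n-1)/2}-\frac n2\,(q-1)^2\,q^{-n}+O(q^{-n}).
\]
\end{theorem}

The only input we take from Burnside theory is Coulon's criterion for equality in $G/G^n$ \cite{C2}, recalled as Theorem~\ref{thm:coulon}. It locates the critical number of windings up to an additive constant. This suffices for Theorem~\ref{thm:main}, but not for the exact constants, where we must also separate elements containing almost critical powers.

First order formulae for escape through small holes around periodic orbits are well known in dynamics, see for instance \cite{KL, FP}. Here there are holes around all periodic orbits at once. We control them by a conditional counting argument of the kind used in \cite{A, PS}. As in \cite{DT}, we count each excursion near a periodic orbit once, at its entrance, and we squeeze a hole between two holes adapted to a partition.

\begin{remark}
The lower bounds for $\omega-\omega_n$ use only the relations $u^n=1$ with $\ell(u)=\tau$. Hence all three theorems hold for every quotient lying between $G/G^n$ and the quotient of $G$ by these relations.
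\end{remark}

\subsection{Structure of the paper}

In Section~\ref{sec:runs} we describe how geodesics follow axes, define the holes, and recall Coulon's criterion. Section~\ref{sec:measure} estimates the measure of the holes and of their intersections; the constant $\kappa$ appears in Section~\ref{ssec:constant}. In Section~\ref{sec:escape} we turn these estimates into an escape rate, and in Section~\ref{sec:main} we deduce Theorem~\ref{thm:main}. Section~\ref{sec:manifold} deals with almost critical powers in $\HH^d$ and proves Theorem~\ref{thm:manifold}. Section~\ref{sec:free}, which depends only on Theorem~\ref{thm:coulon}, proves Theorem~\ref{thm:free}.

Notation: $C$ denotes a positive constant which may change from line to line. It may depend on $G$, $X$, $o$, and on the parameters $a,b,\sigma$ once these are fixed, but never on $n$. We write $x\asymp y$ for $C^{-1}y\le x\le Cy$. We fix $\Delta$ such that every point of $X$ is within $\Delta$ of the orbit $Go$. The Gromov product at $o$ of $y,z\in X\cup\partial X$ is $(y|z)$.

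\section{The structure of runs along axes}
\label{sec:runs}

We use freely the basic geometry of hyperbolic spaces and groups, in particular approximation by trees; see \cite{CDP}.

\subsection{Axes and holes}

Let $\A$ be the set of non-trivial elements of $G$ which are not proper powers. Every non-trivial element is a positive power of a unique $u\in\A$, and its centraliser is $\langle u\rangle$. Put $\cS=\{u\in\A:\ell(u)=\tau\}$.

For $u\in\A$ choose a geodesic $A_u:\R\to X$ from the repelling fixed point $u^-$ to the attracting fixed point $u^+$, parametrised so that $A_u(0)$ is a point nearest to $o$. We call it the \emph{axis} of $u$ and set $t_u=d(o,A_u)$. For $y\in X$, choose $D_u(y)\in\R$ so that $A_u(D_u(y))$ is a point of the axis nearest to $y$. We arrange that $A_{u^{-1}}(s)=A_u(-s)$ and $D_{u^{-1}}=-D_u$. For $\zeta\in\partial X$ let $D_u(\zeta)=\liminf_{y\to\zeta}D_u(y)$.

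We have
\begin{equation}
\label{eq:translate}
d\big(u^jA_u(s),A_u(s+j\ell(u))\big)\le C \qquad \text{for all } j\in\Z,\ s\in\R.
\end{equation}
So $u$ has a conjugate in $\B(\ell(u)+C)$, and $\ell$ takes finitely many values below any bound. Let $\tau_2>\tau$ be its least value on $\A\sm\cS$.

There is $L_0>0$ with the following properties. If $y\in X$ and $D_u(y)\ge L_0$, then any geodesic $[o,y]$ is at Hausdorff distance at most $C$ from the broken path through $o$, $A_u(0)$, $A_u(D_u(y))$, $y$, and
\begin{equation}
\label{eq:run}
d(o,y)\ge t_u+D_u(y)+d(y,A_u)-C.
\end{equation}
Thus $[o,y]$ makes a \emph{run} of length $D_u(y)$ along $A_u$, entering at time $t_u$. Moreover, for $L\ge L_0$ and $y\in X\cup\partial X$,
\begin{equation}
\label{eq:gromov}
(y|u^+)\ge t_u+L+C\ \Longrightarrow\ D_u(y)>L\ \Longrightarrow\ (y|u^+)\ge t_u+L-C.
\end{equation}
For $L\ge L_0$ we define the \emph{hole}
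\[
H_u(L)=\{\zeta\in\partial X: D_u(\zeta)>L\}.
\]

When $X=\HH^d$ no choices are involved, and the level sets of $D_u$ are hyperplanes. Hence $D_u$ is monotone along every geodesic. Also
\begin{equation}
\label{eq:gradient}
|\nabla D_u(y)|=1/\cosh d(y,A_u).
\end{equation}
A convex set at distance $\rho\ge1$ from $A_u$ projects to a subset of $A_u$ of diameter $O(e^{-\rho})$.

The next lemma is classical.

\begin{lemma}
\label{lem:overlap}
If $u,v\in\A$ and $v\ne u^{\pm1}$, then the nearest point projection of $A_u$ to $A_v$ has diameter at most $C(\ell(u)+\ell(v))$.
\end{lemma}

\begin{proof}
Suppose the diameter exceeds $k(\ell(u)+\ell(v))+C$. Then the axes stay within bounded distance of each other along a stretch of length $k(\ell(u)+\ell(v))$. Replacing $v$ by $v^{-1}$ if necessary, they run in the same direction. If $x$ is the first point of the stretch, then \eqref{eq:translate} gives $d(vu^jx,u^jvx)\le C$ for $1\le j\le k$. The number of elements of $G$ moving $x$ by at most $C$ is bounded independently of $x$. If $k$ exceeds this bound, two of the elements $v^{-1}u^{-j}vu^j$ coincide. Then $v$ commutes with a non-trivial power of $u$, so $v=u^{\pm1}$.
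\end{proof}

\subsection{Tolerances}

To treat Theorems~\ref{thm:main} and \ref{thm:manifold} together, we record how accurately the length of a run can be used.

\begin{definition}
\label{def:tol}
We call $\sigma>0$ a \emph{tolerance} if the following hold.
\begin{enumerate}
\item[(a)] There is $K>0$ such that, whenever $u\in\A$, $L\ge L_0$ and $y,z\in X\cup\partial X$ satisfy $(y|z)\ge t_u+L+K$ and $D_u(y)>L+\sigma$, we have $D_u(z)>L$.
\item[(b)] For all large $n$, if $u\in\cS$, $y\in X$ and $D_u(y)>n\tau/2+\sigma$, then $d(o,u^{-n}y)<d(o,y)$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{lem:tol}
Every sufficiently large $\sigma$ is a tolerance. If $X=\HH^d$, then every $\sigma>0$ is a tolerance.
\end{lemma}

\begin{proof}
For large $\sigma$ and $K$, (a) follows from \eqref{eq:gromov} and $(z|u^+)\ge\min\{(z|y),(y|u^+)\}-C$. For (b), write $D=D_u(y)$. By \eqref{eq:translate},
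\[
d(o,u^{-n}y)\le t_u+|D-n\tau|+d(y,A_u)+C.
\]
Since $D-|D-n\tau|\ge\min\{2\sigma,n\tau\}$, comparison with \eqref{eq:run} gives (b) for large $\sigma$.

Now let $X=\HH^d$ and $\sigma>0$. In the situation of (a), parametrise the geodesic $c$ from $y$ to $z$ so that $c(0)$ is its point nearest to $o$. Then $d(o,c(s))\ge(y|z)+|s|-C$. So whenever $c(s)$ lies in the slab $\{L\le D_u\le L+\sigma\}$, its distance from $A_u$ is at least $K+|s|-C-\sigma$. By \eqref{eq:gradient}, the variation of $D_u$ along $c$ inside the slab is at most $4e^{C+\sigma-K}$. For large $K$ this is less than $\sigma$, which proves (a).

For (b), put $r=d(y,A_u)$. In cylindrical coordinates about $A_u$,
\[
\cosh d(o,y)=\cosh t_u\cosh r\cosh D-\sinh t_u\sinh r\cos\theta
\]
for some angle $\theta$. The same formula holds for $u^{-n}y$, with $D-n\tau$ in place of $D$ and with another angle. So it is enough that $\cosh D-\cosh(D-n\tau)>2$. The left side equals $2\sinh(D-n\tau/2)\sinh(n\tau/2)$, which is at least $2\sinh\sigma\sinh(n\tau/2)$.
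\end{proof}

\subsection{Equality in the quotient}

\begin{theorem}[Coulon \cite{C2}]
\label{thm:coulon}
There are $\xi>0$ and $n_0$ such that the following holds for odd $n\ge n_0$. Call $y\mapsto u^{jn}y$ a \emph{move} if $u\in\A$, $j\in\Z$ and
\[
D_u(y)>(n/2-\xi)\,\ell(u).
\]
If $\pi_n(g)=\pi_n(g')$, then there are two finite sequences of moves which send $go$ and $g'o$ to the same point.
\end{theorem}

This is the second theorem in the introduction of the arXiv version of \cite{C2}, in our notation. There a move replaces $y$ by $v^{-n}y$, where $v\ne1$, provided that the overlap of $[o,y]$ with a fixed neighbourhood of the axis of $v$ is at least the minimal displacement of $v^k$, for some $k\ge n/2-\xi$. If $v$ is a power of $u\in\A$, this overlap is $|D_u(y)|+O(1)$, and the displacement is at least $k\ell(u)$. So, after increasing $\xi$, each of those moves is a move in our sense.

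\section{Measuring holes on the boundary}
\label{sec:measure}

Write $U(\zeta,t)=\{\eta\in\partial X:(\zeta|\eta)\ge t\}$. By Coornaert \cite{Co}, $\omega>0$ and there is a Borel probability measure $\nu$ on $\partial X$ such that
\begin{equation}
\label{eq:coornaert}
\#\B(t)\asymp e^{\omega t}, \qquad \nu(U(\zeta,t))\asymp e^{-\omega t} \qquad \text{for } t\ge0,\ \zeta\in\partial X.
\end{equation}
In $\HH^d$ we take $\nu$ to be the visual measure at $o$. From \eqref{eq:gromov} we get
\begin{equation}
\label{eq:holesize}
\nu(H_u(L))\asymp e^{-\omega(t_u+L)}.
\end{equation}

We also fix finite Borel partitions $\Q_t$ of $\partial X$, for $t\ge0$, which refine as $t$ increases and are such that each \emph{cube} $Q\in\Q_t$ satisfies
\[
U(\zeta_Q,t+C)\subset Q\subset U(\zeta_Q,t-C)
\]
for some $\zeta_Q$. They exist because a visual metric on $\partial X$ is doubling, see \cite{KRS}. In $\HH^d$ we use the ball model centred at $o$, and take the radial projections of the dyadic subcubes, of side comparable to $e^{-t}$, of the faces of $[-1,1]^d$.

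If $\sigma$ is a tolerance, then after increasing $K$ we have the following.
\begin{equation}
\label{eq:squeeze}
\text{If $s\ge t_u+L+K$, every cube of $\Q_s$ which meets $H_u(L+\sigma)$ lies in $H_u(L)$.}
\end{equation}

\subsection{Counting entrances}

\begin{lemma}
\label{lem:count}
Let $\zeta\in\partial X$, $t\in\R$, $T\ge1$ and $l\ge\tau$. Then
\[
\sum e^{-\omega t_u}\le CTe^{\omega(l-t)},
\]
where the sum is over $u\in\A$ with $\ell(u)\le l$, $t\le t_u\le t+T$ and $u^+\in U(\zeta,t)$.
\end{lemma}

\begin{proof}
We may assume $t\ge0$. Let $x$ be the point at time $t$ on a ray from $o$ to $\zeta$. Consider those $u$ in the sum with $s\le t_u\le s+1$, where $s\ge t$. For each of them choose $g$ with $d(go,A_u(0))\le\Delta$. A ray from $o$ to $u^+$ passes within $C$ of both $x$ and $A_u(0)$, so $d(go,x)\le s-t+C$. Also $|g^{-1}ug|\le l+C$ by \eqref{eq:translate}. Since $g$ and $g^{-1}ug$ determine $u$, \eqref{eq:coornaert} shows that there are at most $Ce^{\omega(s-t+l)}$ such $u$. Now sum over $s=t,t+1,\ldots,t+\lfloor T\rfloor$.
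\end{proof}

If $Q\in\Q_t$, $t_u\ge t$ and $H_u(L)$ meets $Q$, then $u^+\in U(\zeta_Q,t-C)$. So the lemma applies to the holes which meet a given cube. Next we show that holes indexed by their entrance times are almost disjoint.

\begin{lemma}
\label{lem:pairs}
For $Q\in\Q_t$, $T\ge1$ and $L\ge L_0$,
\[
\sum\nu\big(H_u(L)\cap H_v(L)\cap Q\big)\le CT^2e^{-2\omega L}\nu(Q),
\]
where the sum is over distinct $u,v\in\cS$ with $t\le t_u\le t_v\le t+T$.
\end{lemma}

\begin{proof}
Suppose the two holes meet. Then $v\ne u^{-1}$. A ray to a common point stays within $C$ of $A_u$ during $[t_u,t_u+L]$, and within $C$ of $A_v$ during $[t_v,t_v+L]$. Lemma~\ref{lem:overlap} gives $t_v\ge t_u+L-C$, and \eqref{eq:gromov} gives $v^+\in U(u^+,t_u+L-C)$. For fixed $u$, Lemma~\ref{lem:count} and \eqref{eq:holesize} therefore bound the sum over $v$ by $CTe^{-\omega(t_u+2L)}$. A second application of Lemma~\ref{lem:count} sums this over $u$.
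\end{proof}

\subsection{The contribution from the shortest axes}
\label{ssec:constant}

\begin{proposition}
\label{prop:flux}
There are constants $0<\kappa_-\le\kappa_+<\infty$ such that as $\min\{T,L\}\to\infty$,
\[
\kappa_--o(1)\le\frac{e^{\omega L}}{T\nu(Q)}\sum_{\substack{u\in\cS\\ t\le t_u<t+T}}\nu(H_u(L)\cap Q)\le\kappa_++o(1),
\]
uniformly in $t\ge0$ and $Q\in\Q_t$. If $X=\HH^d$, we may take $\kappa_-=\kappa_+=\kappa$.
\end{proposition}

\begin{proof}[Proof for general $X$]
The upper bound follows from Lemma~\ref{lem:count} and \eqref{eq:holesize}.

For the lower bound, fix $u_1,u_2\in\cS$ with four distinct fixed points. By hyperbolicity, for every $z\in X$ there is $i\in\{1,2\}$ with $(z|u_i^+),(z|u_i^-)\le C$. Given $\zeta\in\partial X$ and $s\ge0$, choose $g$ with $go$ within $\Delta$ of the point at time $s$ on a ray to $\zeta$. Choose $i$ as above for $z=g^{-1}o$, and let $u=gu_ig^{-1}$. Then $A_u$ and the rays from $o$ to $u^\pm$ all pass within $C$ of $go$. Hence $|t_u-s|\le C$ and $(u^+|\zeta)\ge s-C$.

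Apply this with $\zeta=\zeta_{Q'}$, and with $s$ increased by a large constant. We find $C_0$ such that every $Q'\in\Q_s$ contains $H_u(L_0)$ for some $u\in\cS$ with $s\le t_u<s+C_0$. For this $u$ we have $\nu(H_u(L))\ge C^{-1}e^{-\omega L}\nu(Q')$. It remains to sum over the cubes $Q'\subset Q$ of $\Q_s$, and over $s=t+iC_0$ with $0\le i<\lfloor T/C_0\rfloor$.
\end{proof}

For $\HH^d$ we use the equidistribution of common perpendiculars \cite{PP}; see also \cite{OS}. Given a primitive closed geodesic of length $\tau$ in $M$, the number of its lifts within distance $R$ of $o$ is asymptotic to
\[
\frac{\Omega_{d-2}\,\tau}{2^{d-1}(d-1)\vol(M)}\,e^{(d-1)R},
\]
and the directions of the perpendiculars from $o$ to these lifts equidistribute with respect to $\nu$. The direction of the perpendicular to $A_u$ is within $O(e^{-t_u})$ of $u^+$. The elements of $\cS$ correspond to the lifts of the $N$ oriented shortest geodesics. So partial summation gives the weak convergence
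\begin{equation}
\label{eq:equi}
\frac1T\sum_{u\in\cS,\ t_u<T}e^{-\omega t_u}\delta_{u^+}\longrightarrow\beta\nu, \qquad \beta=\frac{\Omega_{d-2}N\tau}{2^{\omega}\vol(M)},
\end{equation}
where $\omega=d-1$.

\begin{proof}[Proof of Proposition~\ref{prop:flux} for $X=\HH^d$]
The hyperplane $\{D_u=L\}$ is at distance $\rho$ from $o$, where $\sinh\rho=\cosh t_u\sinh L$. So $H_u(L)$ is a round cap containing $u^+$, whose angular radius $\theta$ satisfies $\tan\theta=1/\sinh\rho$. As $\min\{t_u,L\}\to\infty$, this gives
\begin{equation}
\label{eq:cap}
\nu(H_u(L))=(\alpha+o(1))\,e^{-\omega(t_u+L)}, \qquad \alpha=\frac{4^{\omega}\,\Omega_{d-2}}{\omega\,\Omega_{d-1}}.
\end{equation}
Note that $\alpha\beta=\kappa$.

Fix a small $\eta>0$. The cubes are uniformly bi-Lipschitz images of Euclidean cubes. So there are functions $0\le\psi_-\le1_Q\le\psi_+\le1$, supported in $U(\zeta_Q,t-C)$, with Lipschitz constants at most $Ce^t/\eta$, and with $\int(\psi_+-\psi_-)\,d\nu\le C\eta\,\nu(Q)$. Let $\psi$ be either of them.

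If $t_u\ge t$, the oscillation of $\psi$ on $H_u(L)$ is $O(e^{-L}/\eta)$. By Lemma~\ref{lem:count}, the terms with $t_u$ in an interval of length $O(\sqrt T)$ contribute $o(1)$ to the normalised sum. In view of \eqref{eq:cap}, and since $\eta$ is arbitrary, it suffices to prove that
\begin{equation}
\label{eq:local}
\frac1T\sum_{\substack{u\in\cS\\ t+\sqrt T\le t_u<t+T}}e^{-\omega(t_u-t)}\psi(u^+)=\beta e^{\omega t}\int\psi\,d\nu+o(1),
\end{equation}
uniformly in $t$ and $Q$.

Choose $g$ with $go$ within $\Delta$ of the point at time $t$ on the ray to $\zeta_Q$. Put $z=g^{-1}o$ and $B(y)=|g|-2(z|y)$. Inside the ball $B(y)=d(z,y)-d(o,y)$, and on the sphere $e^{-B}$ is the conformal derivative of $g$. Define
\[
\phi(\zeta)=\psi(g\zeta)\,e^{-\omega(B(\zeta)-t)}, \qquad \text{so that} \qquad \int\phi\,d\nu=e^{\omega t}\int\psi\,d\nu.
\]
Where $\phi(\zeta)\ne0$ we have $(z|\zeta)=|g|-(go|g\zeta)\le C$. So at such points $\zeta$ is bounded away from $z$ in the Euclidean metric, $|B(\zeta)-t|\le C$, and the gradient of $B$ is bounded. Hence, for fixed $\eta$, the functions $\phi$ form a bounded equicontinuous family. The convergence \eqref{eq:equi} is uniform on such a family.

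Write $u=gvg^{-1}$, so that $t_u=d(z,A_v)$ and $t_v\ge t_u-t-\Delta$. The axis $A_v$ lies in a Euclidean $O(e^{-t_v})$-neighbourhood of $v^+$. The Gromov product is uniformly continuous on pairs of points of the closed ball which are bounded away from each other. So if $\phi(v^+)\ne0$, then
\[
t_u=t_v+B(v^+)+o(1) \qquad \text{as } t_v\to\infty,
\]
uniformly in $t$ and $Q$. Each term of \eqref{eq:local} is therefore $(1+o(1))e^{-\omega t_v}\phi(v^+)$. The range of summation differs from $t_v<T$ only in intervals of length $O(\sqrt T)$, which are negligible by Lemma~\ref{lem:count}. Now \eqref{eq:local} follows from \eqref{eq:equi}.
\end{proof}

\section{The escape rate}
\label{sec:escape}

Fix a tolerance $\sigma$, a real number $b$, and a number $a$ with $\tau/(2\tau_2)<a<1/2$. Put
\[
L=n\tau/2+b.
\]
We consider holes of three kinds, to each of which we assign a \emph{depth}.
\begin{enumerate}
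\item[(I)] $H_u(L)$ for $u\in\cS$, of depth $t_u+L$.
\item[(II)] $H_u(an\ell(u))$ for $u\in\A\sm\cS$, of depth $t_u+an\ell(u)$.
\item[(III)] $H_u(n\tau/3)\cap H_v(n\tau/3)$ for distinct $u,v\in\cS$ with $t_u\le t_v\le t_u+n\tau$, of depth $t_u$.
\end{enumerate}
Let $S^+(R)$ be the set of points of $\partial X$ which lie in no hole of kind (I) of depth at most $R$. Let $S^-(R)\subset S^+(R)$ be the set of points which lie in no hole of any kind of depth at most $R$. Holes of kind (III) will be needed only in Section~\ref{sec:manifold}.

\begin{proposition}
\label{prop:escape}
As $n\to\infty$,
\begin{align}
\limsup_{R\to\infty}\frac1R\log\nu(S^+(R))&\le-(\kappa_--o(1))\,e^{-\omega(L+\sigma)},\label{eq:upper}\\
\liminf_{R\to\infty}\frac1R\log\nu(S^-(R))&\ge-(\kappa_++o(1))\,e^{-\omega(L-\sigma)}.\label{eq:lower}
\end{align}
\end{proposition}

\begin{proof}
We divide time into blocks of length $T=n^2$. Thus $T/L\to\infty$ while $Te^{-\omega L}\to0$.

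We begin with \eqref{eq:upper}. Let $E_i$ be the union of the cubes of $\Q_{(i+1)T}$ which meet some $H_u(L+\sigma)$ with $u\in\cS$ and $iT\le t_u<(i+1)T-n\tau$. For large $n$, \eqref{eq:squeeze} shows that $E_i$ is disjoint from $S^+(R)$ if $R\ge(i+1)T$. Bonferroni's inequality, Proposition~\ref{prop:flux} and Lemma~\ref{lem:pairs} give
\[
\nu(E_i\cap Q)\ge\theta_-\,\nu(Q) \quad \text{for all } Q\in\Q_{iT}, \qquad \text{where } \theta_-=(\kappa_--o(1))Te^{-\omega(L+\sigma)}.
\]
The complement of $E_0\cup\dots\cup E_{i-1}$ is a union of cubes of $\Q_{iT}$. Hence $\nu(S^+(R))\le(1-\theta_-)^{\lfloor R/T\rfloor}$, which proves \eqref{eq:upper}.

For \eqref{eq:lower}, give each hole a label $(i,i+k)$. Here $i=\lfloor t_u/T\rfloor$, while $k=2$ for kinds (I) and (III), and $k=2+\lceil an\ell(u)/T\rceil$ for kind (II). Let $E_{ij}$ be the union of the cubes of $\Q_{jT}$ which meet a hole labelled $(i,j)$. By \eqref{eq:squeeze}, $E_{ij}$ is covered by the same holes with their lengths decreased by $\sigma$. We now find numbers $p_k$ such that
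\[
\nu(E_{i,i+k}\cap Q)\le p_k\,\nu(Q) \qquad \text{for all } i\ge0,\ Q\in\Q_{iT}.
\]
By Proposition~\ref{prop:flux} and Lemma~\ref{lem:pairs} we may take
\[
p_2=(\kappa_++o(1))Te^{-\omega(L-\sigma)}+CT^2e^{-2\omega n\tau/3},
\]
and the second term is $o(Te^{-\omega L})$. By Lemma~\ref{lem:count}, the enlarged holes of kind (II) with $iT\le t_u<(i+1)T$ and $\ell(u)\ge l$ cover a proportion of $Q$ which is at most
\[
CT\sum_{s\ge0}e^{\omega(l+s+1)}e^{-\omega an(l+s)}\le CTe^{-\omega(an-1)l}.
\]
So we may take $p_3=CTe^{-\omega an\tau_2}$, and $p_k=CTe^{-\omega(k-3)T/2}$ for $k\ge4$. Since $a\tau_2>\tau/2$,
\[
p:=p_2+\sum_{k\ge3}2^kp_k=(\kappa_++o(1))Te^{-\omega(L-\sigma)}.
\]
Put $\theta=p(1+4p)$. For large $n$ we have $p\le1/4$, and then
\begin{equation}
\label{eq:LLL}
\sum_{k\ge2}p_k(1-\theta)^{-(k-1)}\le\frac p{1-\theta}\le\theta.
\end{equation}

Let $Z_J$ be the complement of $\bigcup_{j\le J}\bigcup_iE_{ij}$. It is a union of cubes of $\Q_{JT}$, and $Z_0=\partial X$. We claim that $\nu(Z_J)\ge(1-\theta)\nu(Z_{J-1})$ for all $J\ge1$. If this holds for all smaller indices, then
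\[
\nu(Z_{J-1})-\nu(Z_J)\le\sum_{k=2}^J\nu(E_{J-k,J}\cap Z_{J-k})\le\sum_{k=2}^Jp_k\,\nu(Z_{J-k})\le\theta\,\nu(Z_{J-1}),
\]
where the last step uses the inductive hypothesis and \eqref{eq:LLL}. This proves the claim.

A hole of depth at most $R$ has a label $(i,j)$ with $j\le R/T+3$. Therefore $\nu(S^-(R))\ge(1-\theta)^{R/T+3}$, and \eqref{eq:lower} follows.
\end{proof}

\section{Completion of the proof of Theorem~\ref{thm:main}}
\label{sec:main}

\subsection{The lower bound for $\omega-\omega_n$}

\begin{proposition}
\label{prop:gap}
For every tolerance $\sigma$,
\[
\omega-\omega_n\ge(\kappa_--o(1))\,e^{-3\omega\sigma}e^{-\omega\tau n/2}.
\]
\end{proposition}

\begin{proof}
Take $b=2\sigma$ in Section~\ref{sec:escape}. Call $g$ \emph{minimal} if $|g|$ is least in its coset modulo $G^n$. Every element of $\pi_n(\B(r))$ has a minimal representative in $\B(r)$. By Definition~\ref{def:tol}(b), a minimal $g$ satisfies $D_u(go)\le L-\sigma$ for all $u\in\cS$.

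Let $g$ be minimal with $r\le|g|<r+1$. Every point of $X$ lies within $C$ of a ray from $o$, so there is $\zeta_g\in\partial X$ with $(\zeta_g|go)\ge r-C$. Then $(\zeta|go)\ge r-C$ for all $\zeta\in U(\zeta_g,r)$. Definition~\ref{def:tol}(a) now shows that $U(\zeta_g,r)\subset S^+(r-C-K)$.

If $\zeta\in U(\zeta_g,r)$, then $go$ is within $C$ of the point at time $r$ on a ray to $\zeta$. So these sets have bounded overlap as $g$ varies. By \eqref{eq:coornaert}, the number of minimal $g$ with $r\le|g|<r+1$ is at most $Ce^{\omega r}\nu(S^+(r-C-K))$. We conclude by summing over integers $r$ and applying \eqref{eq:upper}.
\end{proof}

\subsection{The upper bound for $\omega-\omega_n$}

Given $\zeta\in\partial X$ and $R>0$, choose $g=g(\zeta)$ with $go$ within $\Delta$ of the point at time $R$ on a ray to $\zeta$. Then $(go|\zeta)\ge R-C$, while $(go|u^+)\le R+\Delta$ for every $u\in\A$. By \eqref{eq:gromov} and hyperbolicity, there is a constant $C_1$, depending only on $G$, $X$ and $o$, such that for all $L_1\ge L_0$,
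\[
D_u(go)>L_1+C_1\quad\Longrightarrow\quad\zeta\in H_u(L_1)\ \text{ and }\ t_u+L_1\le R.
\]

Take $b=-\xi\tau-C_1$, and let $\zeta\in S^-(R)$. Then $D_u(go)\le(n/2-\xi)\tau$ for $u\in\cS$. For $u\in\A\sm\cS$ and large $n$,
\[
D_u(go)\le an\ell(u)+C_1\le(n/2-\xi)\ell(u).
\]
So no move applies to $go$. By Theorem~\ref{thm:coulon}, $\pi_n$ is injective on $\{g(\zeta):\zeta\in S^-(R)\}$ for large odd $n$.

The points $\zeta$ giving any one element $g$ lie in a set of measure at most $Ce^{-\omega R}$. Hence
\[
\#\pi_n(\B(R+\Delta))\ge C^{-1}e^{\omega R}\nu(S^-(R)).
\]
Now \eqref{eq:lower} gives $\omega-\omega_n\le Ce^{-\omega\tau n/2}$. Together with Proposition~\ref{prop:gap}, this proves Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:manifold}}
\label{sec:manifold}

In this section $X=\HH^d$ and $\sigma\in(0,1)$ is fixed. By Lemma~\ref{lem:tol} and Propositions~\ref{prop:flux} and \ref{prop:gap}, the lower limit in Theorem~\ref{thm:manifold} is at least $\kappa$. For the opposite inequality we must keep elements to which moves do apply.

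Call $u\in\cS$ \emph{long for $g$} if $D_u(go)\ge2n\tau/5$. Let $W_n$ be the set of $g\in G$ such that:
\begin{enumerate}
\item[(W1)] $D_u(go)\le n\tau/2-\sigma$ for all $u\in\cS$;
\item[(W2)] $D_u(go)\le an\ell(u)+\Delta$ for all $u\in\A\sm\cS$;
\item[(W3)] $|t_u-t_v|>n\tau$ whenever $u\ne v$ are both long for $g$.
\end{enumerate}
Since $D_{u^{-1}}=-D_u$, the bounds (W1) and (W2) hold for $|D_u(go)|$ as well.

\begin{proposition}
\label{prop:inject}
For all large odd $n$, the map $\pi_n$ is injective on $W_n$.
\end{proposition}

The difficulty, familiar from the Novikov--Adian theory \cite{A}, is that reversing some runs might create a long power of a new element, to which a further move applies. We will show that any such power comes from a long power already present in $g$. Throughout, $o(1)$ refers to $n\to\infty$ and is uniform in all other data.

\subsection{Right-angled paths}

\begin{lemma}
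\label{lem:right}
Let $z_0,\dots,z_s$ be the vertices of a broken geodesic in $\HH^d$ with right angles at $z_1,\dots,z_{s-1}$. Suppose that every side other than the first and the last has length at least $\Lambda$, where $\Lambda$ is sufficiently large. Then:
\begin{enumerate}
\item[(a)] the path is at Hausdorff distance at most $C$ from $[z_0,z_s]$, and its vertices project to $[z_0,z_s]$ in their given order;
\item[(b)] for $1\le i\le s-2$, the projections of $z_0$ and $z_s$ to the line through $z_i$ and $z_{i+1}$ are within $Ce^{-\Lambda}$ of $z_i$ and $z_{i+1}$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may assume that the first and last sides are not degenerate. We show by downward induction that the angle at $z_i$ between $z_{i+1}$ and $z_s$ is at most $Ce^{-\Lambda}$, for $1\le i\le s-1$. It is zero for $i=s-1$. If the bound holds at $z_{i+1}$, the triangle $z_iz_{i+1}z_s$ has angle at least $\pi/3$ there. So $z_{i+1}$ is within an absolute constant of $[z_i,z_s]$. As $d(z_i,z_{i+1})\ge\Lambda$, the bound holds at $z_i$, with an absolute constant.

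By symmetry, the same bound holds for the angle at $z_i$ between $z_{i-1}$ and $z_0$. Hence the angles at $z_i$ between $z_0$ and $z_s$, and between $z_0$ and $z_{i+1}$, are at least $\pi/3$. The first shows that $z_i$ is within $C$ of $[z_0,z_s]$. The second shows that $d(z_0,z_{i+1})\ge d(z_0,z_i)+d(z_i,z_{i+1})-C$. With convexity of the distance function, this gives (a).

The segments $[z_i,z_0]$ and $[z_{i+1},z_s]$ leave the line in (b) at angles $\pi/2+O(e^{-\Lambda})$, which gives (b).
\end{proof}

Fix $g\in W_n$, and list its long elements as $u_1,\dots,u_r$ in order of increasing $t_u$. The axis $A_{u_i}$ projects to $[o,go]$ within $C$ of the time interval $[t_{u_i},t_{u_i}+D_{u_i}(go)]$. By (W1) and (W3), these intervals are at least $n\tau/2$ apart. So $A_{u_i}$ and $A_{u_{i+1}}$ have a common perpendicular $[q_i,p_{i+1}]$, of length at least $n\tau/2-C$.

Let $p_1$ be the projection of $q_0:=o$ to $A_{u_1}$, and let $q_r$ be the projection of $p_{r+1}:=go$ to $A_{u_r}$. Then $p_i$ and $q_i$ are within $C$ of the projections of $o$ and $go$ to $A_{u_i}$. Write $s_i=d(p_i,q_i)$, so that $s_i=D_{u_i}(go)+O(1)$.

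For $\bj=(j_1,\dots,j_r)\in\Z^r$ define
\[
c_1=1,\qquad c_{i+1}=c_iu_i^{j_in},\qquad w_i=c_iu_ic_i^{-1},\qquad y_{\bj}=c_{r+1}go.
\]
Then $y_{\mathbf 0}=go$. Applying $w_i^{kn}$ to $y_{\bj}$ adds $k$ to the $i$th coordinate of $\bj$.

We join $o$ to $y_{\bj}$ by a path $\gamma_{\bj}$ made alternately of
\begin{itemize}
\item the \emph{bridges} $c_{i+1}[q_i,p_{i+1}]$, for $0\le i\le r$;
\item the \emph{axial sides} $c_i[p_i,u_i^{j_in}q_i]\subset A_{w_i}$, for $1\le i\le r$.
\end{itemize}
The $i$th axial side starts at $x_i:=c_ip_i$ and has signed length $s_i+j_in\tau$. So Lemma~\ref{lem:right} applies to $\gamma_{\bj}$ with $\Lambda=n\tau/3$. It shows that the projection of $o$ to $A_{w_i}$ is within $o(1)$ of $x_i$, and that $D_{w_i}(y_{\bj})=s_i+j_in\tau+o(1)$. Comparing with the case $\bj=\mathbf 0$ and using (W1), we obtain for large $n$
\begin{equation}
\label{eq:round}
|D_{w_i}(y_{\bj})-j_in\tau|\le n\tau/2-\sigma/2.
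\end{equation}
We call the index $i$, its axial side and its axis \emph{turned} if $j_i\ne0$.

\subsection{Moves create no new runs}

\begin{lemma}
\label{lem:nonew}
Let $n$ be large. If $v\in\A$ and $D_v(y_{\bj})>(n/2-\xi)\ell(v)$, then $v=w_i^{\pm1}$ for some $i$.
\end{lemma}

\begin{proof}
Suppose not. Write $y=y_{\bj}$, $\ell=\ell(v)$ and $D=D_v(y)$. The segment
\[
I=A_v\big([2\sqrt n\,\ell,\ D-2\sqrt n\,\ell]\big)
\]
has length at least $(n/2-5\sqrt n)\ell$, and lies within a constant $C_2$ of $\gamma_{\bj}$. We say that a side of $\gamma_{\bj}$ is \emph{near} $I$ if it comes within $C_2$ of $I$.

For $w\in\cS\sm\{v^{\pm1}\}$, Lemma~\ref{lem:overlap} shows that each of $A_w$ and $A_v$ projects to the other in a set of diameter at most $C\ell$. Call $A_w$ \emph{central} if
\[
\sqrt n\,\ell\le D_v\le D-\sqrt n\,\ell \quad\text{on } A_w.
\]
The axis of any axial side near $I$ is central.

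The half-space $\{D_v\le0\}$ contains $o$ and $v^-$, and the half-space $\{D_v\ge D\}$ contains $y$ and $v^+$. Both are at distance at least $\sqrt n\,\tau$ from any central axis. Therefore:
\begin{equation}
\label{eq:central}
\begin{gathered}
\text{the projections of $o$ and $y$ to a central axis are within $o(1)$}\\
\text{of the projections of $v^-$ and $v^+$, respectively.}
\end{gathered}
\end{equation}

\emph{Case 1: $v\in\cS$.} By \eqref{eq:central}, a central axis $A_w$ has $|D_w(y)|\le C$. So no axial side is near $I$. Distinct bridges are far apart by Lemma~\ref{lem:right}(a), and $I$ is connected. Hence $I$ lies within $C_2$ of a single bridge $c_{i+1}[q_i,p_{i+1}]$.

Put $v'=c_{i+1}^{-1}vc_{i+1}$. The axis of $v'$ follows the bridge $[q_i,p_{i+1}]$ of $\gamma_{\mathbf 0}$, and hence follows $[o,go]$, for a length $|I|$. By monotonicity of $D_{v'}$ along geodesics, $|D_{v'}(go)|\ge|I|-C$. So $v'$ or its inverse is one of $u_1,\dots,u_r$. This is impossible, because the projections to $[o,go]$ of such an axis and of a bridge overlap in length at most $C$.

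Thus the lemma holds for elements of $\cS$. With \eqref{eq:round}, this gives the following fact.
\begin{equation}
\label{eq:turned}
\begin{gathered}
\text{For $w\in\cS$, we have $|D_w(y)|>n\tau/2$ exactly when $w=w_i^{\pm1}$ with $i$ turned.}\\
\text{In that case $w_i^{j_in}=w^{jn}$, where $j$ is the integer nearest to $D_w(y)/(n\tau)$.}
\end{gathered}
\end{equation}

\emph{Case 2: $v\notin\cS$, and no turned side is near $I$.} Removing the turned sides cuts $\gamma_{\bj}$ into pieces which are far apart. Each piece is a translate of a subpath of $\gamma_{\mathbf 0}$. The segment $I$ lies within $C_2$ of one piece. So some conjugate $v'$ of $v$ has $|D_{v'}(go)|\ge|I|-C$. This contradicts (W2), as $a<1/2$.

\emph{Case 3: $v\notin\cS$, and some turned side is near $I$.} We first show that the central turned axes are arranged periodically.

Suppose that $i$ is turned, and that $A_{w_i}$ and $v^kA_{w_i}$ are both central. Since $v$ fixes $v^\pm$, \eqref{eq:central} gives
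\[
D_{v^kw_iv^{-k}}(y)=D_{w_i}(y)+o(1).
\]
By the margin $\sigma/2$ in \eqref{eq:round}, both sides have the same nearest multiple of $n\tau$. So \eqref{eq:turned} shows that $v^kA_{w_i}$ is the axis of a turned index $i'$, and that
\begin{equation}
\label{eq:periodic}
w_{i'}^{j_{i'}n}=v^kw_i^{j_in}v^{-k},\qquad d(x_{i'},v^kx_i)=o(1).
\end{equation}
The second estimate uses \eqref{eq:central} again.

By \eqref{eq:central}, a central turned side lies within $C$ of $A_v$. Also $D_v$ increases along $[o,y]$. So by Lemma~\ref{lem:right}(a), the numbers $D_v(x_i)$ for central turned indices increase with $i$, in steps of at least $n\tau/4$.

There is a central turned axis by assumption. Translating it by a power of $v$, we find a turned index $i_0$ with $D_v(x_{i_0})=2\sqrt n\,\ell+O(\ell)$. Put $k_*=\lfloor n/2-6\sqrt n\rfloor$. For $0\le k\le k_*$ the axis $v^kA_{w_{i_0}}$ is central, so it belongs to a turned index $i_k$, and $i_0<i_1<\dots<i_{k_*}$. Every axis with index between $i_0$ and $i_{k_*}$ is central as well.

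It follows that for $0\le k<k_*$, the isometry $v^k$ maps the turned axes with indices in $[i_0,i_1)$ bijectively, and in order, onto those with indices in $[i_k,i_{k+1})$. Since $c_{i+1}=w_i^{j_in}c_i$, the first part of \eqref{eq:periodic} gives
\[
c_{i_{k+1}}c_{i_k}^{-1}=v^k\,c_{i_1}c_{i_0}^{-1}\,v^{-k}.
\]
Put $f=c_{i_1}^{-1}vc_{i_0}$. By induction, $c_{i_k}^{-1}v^kc_{i_0}=f^k$. Writing $p=p_{i_0}$, the second part of \eqref{eq:periodic} becomes
\[
d(p_{i_k},f^kp)=o(1)\qquad\text{for } 0\le k\le k_*.
\]

Thus $p,fp,\dots,f^{k_*}p$ lie within $C$ of $[o,go]$, in this order, at consecutive distances at least $n\tau/3$. In particular $f\ne1$ and $d(p,f^2p)\ge2d(p,fp)-C$. It follows that $\ell(f)\ge d(p,fp)-C\ge n\tau/4$, and that $p$ is within $C$ of the axis of $f$. If $f$ is a positive power of $u\in\A$, then
\[
|D_u(go)|\ge k_*\ell(f)-C\ge k_*\max\{\ell(u),n\tau/4\}-C.
\]
This contradicts (W1) if $u\in\cS$, and (W2) otherwise.
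\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inject}]
By Lemma~\ref{lem:nonew}, every point reached from $go$ by moves is of the form $y_{\bj}$. Suppose $g,g'\in W_n$ and $\pi_n(g)=\pi_n(g')$. Theorem~\ref{thm:coulon} gives a point $y=y_{\bj}=y'_{\bj'}$, where primes refer to the construction for $g'$. Note that \eqref{eq:turned} holds for both descriptions of $y$.

Suppose some $w\in\cS$ has $|D_w(y)|>n\tau/2$. Replace $y$ by $w^{-jn}y$, where $j$ is the integer nearest to $D_w(y)/(n\tau)$. By \eqref{eq:turned}, this replaces one non-zero coordinate of $\bj$, and one of $\bj'$, by zero. After finitely many steps there is no such $w$. Then $\bj$ and $\bj'$ both vanish, so $go=g'o$ and $g=g'$.
\end{proof}

\subsection{From surviving rays to group elements}

Take $b=-2\sigma$ in Section~\ref{sec:escape}, and let $\zeta\in S^-(R+2n\tau)$. Consider the elements $u\in\cS$ with $\zeta\in H_u(n\tau/3)$ and $t_u\le R+2n\tau$. As $\zeta$ avoids the holes of kind (III), their entrance times are more than $n\tau$ apart. So we may choose $R'\in[R,R+n\tau]$ outside all the corresponding intervals $[t_u,t_u+3n\tau/4]$. Let $x$ be the point at time $R'$ on the ray to $\zeta$, and choose $g$ with $d(go,x)\le\Delta$. We check that $g\in W_n$ when $n$ is large.

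For all $u\in\A$ we have $D_u(go)\le D_u(x)+\Delta$. If $D_u(x)>L_1\ge L_0$, then monotonicity gives $\zeta\in H_u(L_1)$, and \eqref{eq:run} gives $t_u+L_1\le R'+C$. Since $\zeta$ avoids the holes of kind (II), this proves (W2). It also shows that every $u$ which is long for $g$ has $\zeta\in H_u(n\tau/3)$ and $t_u<R'$. This proves (W3).

It remains to prove (W1) for long $u$. Since $\zeta$ avoids the holes of kind (I), we have $D_u(x)\le D_u(\zeta)\le n\tau/2-2\sigma$. By the choice of $R'$,
\[
d(x,A_u)\ge R'-t_u-D_u(x)\ge n\tau/4.
\]
So \eqref{eq:gradient} gives $D_u(go)\le D_u(x)+o(1)$, and (W1) holds.

The points $\zeta$ giving any one element $g$ lie in a set of measure at most $Ce^{-\omega R}$. By Proposition~\ref{prop:inject},
\[
\#\pi_n\big(\B(R+n\tau+\Delta)\big)\ge C^{-1}e^{\omega R}\,\nu\big(S^-(R+2n\tau)\big).
\]
Let $R\to\infty$ and apply \eqref{eq:lower} with $\kappa_+=\kappa$. This yields
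\[
\omega-\omega_n\le(\kappa+o(1))\,e^{3\omega\sigma}e^{-\omega\tau n/2}.
\]
As $\sigma$ was arbitrary, Theorem~\ref{thm:manifold} follows. \qed

\section{Proof of Theorem~\ref{thm:free}}
\label{sec:free}

Now $G$ is free of rank $m$ and $X$ is its standard Cayley tree. Write $n=2h+1$. A \emph{syllable} of a reduced word is a maximal subword which is a power of one generator. Call a reduced word \emph{short} if all its syllables have length at most $h$. If no syllable of $w$ has exponent divisible by $n$, let $\bar w$ be the short word obtained by reducing each exponent modulo $n$.

\subsection{The upper bound for $\lambda_n$}

Every element of $B(m,n)$ has a shortest representative, and this is a short word. Put $\varphi(z)=2(z+\dots+z^h)$. The short words with $j\ge1$ syllables have generating function $m(m-1)^{j-1}\varphi(z)^j$. Hence $\lambda_n\le\mu_n:=1/z_n$, where $z_n>0$ solves $(m-1)\varphi(z_n)=1$.

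We have $\mu_n\to q$, and the equation for $z_n$ rearranges to $q-\mu_n=(q-1)\mu_n^{-h}$. So $q-\mu_n$ is exponentially small, and
\[
\mu_n^{-h}=q^{-h}\Big(1+\frac{h(q-\mu_n)}q+O\big(h^2(q-\mu_n)^2\big)\Big).
\]
Substituting this back gives
\begin{equation}
\label{eq:mu}
\mu_n=q-(q-1)q^{-h}-h(q-1)^2q^{-n}+O(h^2q^{-3h}).
\end{equation}
It remains to prove that $\lambda_n\ge\mu_n-Cq^{-n}$.

\subsection{The lower bound for $\lambda_n$}

Put $k=\lfloor n/2-\xi\rfloor-1$. Let $V$ be the set of short words in which no block of two or more consecutive syllables is repeated $k$ times in a row.

\begin{lemma}
\label{lem:freeinject}
For large odd $n$, the map $\pi_n$ is injective on $V$.
\end{lemma}

\begin{proof}
Suppose that $\bar w$ is defined and belongs to $V$. In the tree, a move replaces a reduced word $w=w_1v^{k+1}w_2$, with $v$ cyclically reduced, by the reduced form of $w_1v^{k+1+jn}w_2$.

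Suppose $v$ involves two generators. Write $v=v_1v_2$, cutting between two of its syllables. Then $v^{k+1}=v_1(v_2v_1)^kv_2$, and each copy of $v_2v_1$ consists of at least two whole syllables of $w$. This repetition persists in $\bar w$, which is impossible.

So $v$ is a power of a generator, and the move changes one exponent by a multiple of $n$. The new word $w'$ again has $\bar w'$ defined, and $\bar w'=\bar w$. Hence two distinct words of $V$ cannot be sent to the same word by moves, and Theorem~\ref{thm:coulon} applies.
\end{proof}

For $0<z<1$, let $y_j$ be the sum of $z^{|w|}$ over the words $w\in V$ with $j$ syllables. So $y_0=1$, and we set $y_j=0$ for $j<0$. Append a syllable of length at most $h$ to a word of $V$. The result either lies in $V$, or is a word of $V$ followed by $k$ copies of a block of $p\ge2$ syllables. Therefore
\begin{equation}
\label{eq:recursion}
y_j\ge(m-1)\varphi(z)\,y_{j-1}-\sum_{p\ge2}\big(m\varphi(z^k)\big)^p\,y_{j-pk}.
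\end{equation}

Take $z=z_n+Aq^{-n}$, with $A>0$ to be fixed. Then $(m-1)\varphi(z)\ge1+2Aq^{-n}$. By \eqref{eq:mu}, $z^k\le2q^{-k}$ once $n$ is large in terms of $A$. Since $2k\ge n-2\xi-4$, we then have
\[
\sum_{p\ge2}\big(m\varphi(z^k)\big)^p\le C_3q^{-n},
\]
where $C_3$ does not depend on $A$. Choose $A=C_3$. Induction using \eqref{eq:recursion} now shows that $y_j\ge y_{j-1}$ for all $j\ge1$.

So $\sum_{w\in V}z^{|w|}$ diverges. By Lemma~\ref{lem:freeinject},
\[
\lambda_n\ge1/z\ge\mu_n-Aq^{2-n}.
\]
With \eqref{eq:mu}, this proves Theorem~\ref{thm:free}. \qed

\end{document}
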